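\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ti}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

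\begin{document}

\title{Non-Archimedean Limits of Hermite--Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hermite--Einstein metrics of an algebraic family of stable vector bundles on a polarized manifold converge, in the hybrid topology, to a continuous non-Archimedean metric. The limit is Galois invariant and independent of the K\"ahler form. No assumption is made on how the bundles degenerate. In particular, norms, curvature and small eigenvalues obey power laws along every one-parameter degeneration.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a complex projective manifold of dimension $n\ge2$, with a K\"ahler form $\omega\in c_1(\cO_X(1))$. By the Donaldson--Uhlenbeck--Yau theorem \cite{Don85,Don87,UY86}, a slope stable vector bundle on $X$ has a Hermite--Einstein metric, unique up to scale. The hypothesis is algebraic, while the metric is transcendental. We ask how much of the metric is determined by algebra when the bundle degenerates.

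Jonsson, McCleerey and Shivaprasad \cite{JMS22} approach the theorem in the way one approaches the Yau--Tian--Donaldson conjecture, by passing from a diverging path of metrics to a non-Archimedean limit. Their bundle is fixed, and the limit is a filtration by subsheaves. When the bundle varies, the Hermite--Einstein metrics themselves diverge, and their curvature may concentrate at many scales. The limit should then be a metric on a Berkovich space. We show that this limit exists.

Let $T$ be a complex algebraic variety and $\cE$ an algebraic vector bundle of rank $m$ on $X\times T$. We assume that $E_b:=\cE|_{X\times\{b\}}$ is slope stable for all $b\in T$, and that $\det\cE$ is identified with the pullback of a line bundle $D$ on $X$. Fix a Hermite--Einstein metric $h_D$ on $D$, and let $h_b$ be the Hermite--Einstein metric on $E_b$ with determinant $h_D$.

For an affine variety $Y$, the \emph{hybrid space} $Y^{\mathrm{hyb}}$ consists of the multiplicative seminorms on $\C[Y]$ which restrict to $|\cdot|^\rho$ on $\C$ for some $\rho\in[0,1]$, with the topology of pointwise convergence \cite{Ber09}. General varieties are treated by gluing. The locus $\rho>0$ is $Y(\C)\times(0,1]$, and is dense \cite{Jon16}. The locus $\rho=0$ is the Berkovich space $Y^{\mathrm{an}}$ for the trivial absolute value. We call $f\colon Y(\C)\to[0,\infty)$ \emph{hybrid continuous} if $(y,\rho)\mapsto f(y)^\rho$ extends to a continuous real function on $Y^{\mathrm{hyb}}$, and we then write $f^{\NA}$ for the restriction to $Y^{\mathrm{an}}$.

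\begin{thmA}
The norm defined by the metrics $h_b$ is a hybrid continuous function on the total space of $\cE$. Its limit $h^{\NA}$ is an ultrametric norm on each fiber of $\cE^{\mathrm{an}}$. This limit does not depend on $\omega\in c_1(\cO_X(1))$, and is invariant under $\mathrm{Aut}(\C/k_0)$ whenever the algebraic data are defined over a subfield $k_0\subset\C$.
\end{thmA}

The theorem controls the metric at every point of $X$, including the points inside the bubbles. Its proof also controls the size of the bubbles, and the rate at which $E_b$ approaches a direct sum. Let $\Theta_b$ be the curvature of $h_b$, and let $0=\lambda_0(b)<\lambda_1(b)\le\dots$ be the eigenvalues of $\dbar^*\dbar$ on $\End E_b$.

\begin{thmB}
The functions $1+\sup_X|\Theta_b|$ and $\min\{1,\lambda_i(b)\}$, $i\ge1$, are hybrid continuous on $T$. Their limits are positive, independent of $\omega$, and Galois invariant in the sense of Theorem~A.
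\end{thmB}

Over a curve we obtain the following statement, which may be compared with Schmid's norm estimates in Hodge theory \cite{Sch73}.

\begin{corC}
Let $T$ be the complement of a point in a smooth curve, and $t$ a local parameter at that point. Let $t\mapsto e(t)\in E_t$ be a holomorphic map from a punctured disc to the total space of $\cE$, meromorphic at $0$ and not contained in the zero section. Then there are real numbers $\alpha,\beta,\ell_i$, independent of $\omega$, such that as $t\to0$,
\[
|e(t)|_{h_t}=|t|^{\alpha+o(1)},\qquad 1+\sup_X|\Theta_t|=|t|^{-\beta+o(1)},\qquad \min\{1,\lambda_i(t)\}=|t|^{\ell_i+o(1)}.
\]
\end{corC}

We do not obtain closed formulas for the exponents, and we do not know whether they are rational.

The usual variational argument shows that any limit minimizes a non-Archimedean Donaldson functional. This is not enough, because minimizers need not be unique: the semistable extension of a family given by Langton's theorem \cite{Lan75} can be modified along any subsheaf of the central fiber with the same slope. The choice among the minimizers is made by terms of size $|t|^c$, some of which come from the bubbles.

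We compare two degenerating sequences with the same hybrid limit through an abstract isomorphism of valued fields. There are three steps. First, the limit of a metric at the generic point of $X$ determines its limit on all small balls (Theorem~\ref{thm:local}). Second, among the minimizers, the Hermite--Einstein metric is singled out by a lexicographic property of its small eigenvalues (Theorem~\ref{thm:select}). Third, the exponents of these eigenvalues are preserved by the isomorphism (Theorem~\ref{thm:transfer}).

\medskip
\noindent{\bf Comparison with previous works:}
The limit at unit scale of a sequence of Hermite--Einstein connections, modulo unitary gauge, is a reflexive sheaf together with a cycle of codimension two \cite{BS94,Tia00}. Greb, Sibley, Toma and Wentworth \cite{GSTW21} related these limits to algebraic compactifications; see also the recent paper \cite{Zho26} on K\"ahler surfaces. Such a limit forgets the divergent complex gauge transformation and the scales of the bubbles, which are our subject. Proposition~\ref{prop:basis} follows the method of \cite{GSTW21}. The asymptotics of the Donaldson functional on Fubini--Study metrics were studied by Hashimoto and Keller \cite{HK21}.

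Chen and Sun \cite{CS20,CS21} proved that the tangent cone of one singular connection at one point is an algebraic invariant. Theorem~\ref{thm:local} concerns varying connections and moving centers. We take from their work the three circle lemma and the idea of producing sections by counting dimensions.

For the heat flow on a fixed bundle, precise asymptotics were obtained by Haiden, Katzarkov, Kontsevich and Pandit on curves \cite{HKKP18}, and by Lam for semistable bundles with locally free graded object \cite{Lam26}. There is no bubbling in these cases. Hybrid convergence is known for several scalar objects, such as Calabi--Yau volume forms \cite{BJ17} and equilibrium measures \cite{Fav20}. Ultrapowers are used to study degenerations in \cite{DHL23,FG24}. Our lexicographic principle has a finite dimensional relative in the max-balancing of weighted graphs \cite{SS91}.

\medskip
\noindent{\bf Organization:}
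Section~\ref{sec:back} contains conventions and preliminary results. The three steps above occupy Sections~\ref{sec:local}, \ref{sec:flow} and~\ref{sec:transfer}. They are combined in Section~\ref{sec:final}.

\section{Background Material}\label{sec:back}

Our statements are Zariski local on $T$. We therefore assume that $T$ is closed in an affine space, with norm $|b|$. We fix a countable field $k_0\subset\C$ over which the algebraic data are defined. Constants $C,c>0$ are independent of $b$, and $\|\cdot\|$ without a subscript is an $L^2$ norm.

\subsection{The Donaldson functional and the heat flow}
All global metrics on $E=E_b$ have determinant $h_D$. Write $K=K_h$ for the trace-free part of $\sqrt{-1}\Lambda\Theta_h$, and $\Delta=\sqrt{-1}\Lambda\partial\dbar$. Let $d_\infty(h,h')$ be the supremum of the operator norm of $\log(h^{-1}h')$. For sections of $\End E$ we have
\begin{equation}\label{bochner}
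\|\partial u\|^2-\|\dbar u\|^2=\int_X\langle[K,u],u\rangle .
\end{equation}
Suppose $|K|\le C_0$. Then $\|\Theta_h\|\le C$ by the Chern--Weil formula, and holomorphic sections satisfy uniform mean value inequalities. If $u$ is a combination of eigensections of $\dbar^*\dbar$, or of $\nabla^*\nabla$, with eigenvalues at most $1$, then comparison with the scalar heat kernel gives
\begin{equation}\label{sup}
\sup|u|+\sup|\nabla^*\nabla u|\le C\|u\|.
\end{equation}
In particular, the number of such eigenvalues is bounded.

The Donaldson functional $\cM$ has differential $\int\tr(Kh^{-1}\dot h)$ and is convex on geodesics. We normalize it by $\cM(h_b)=0$, so that $\cM\ge0$. The heat flow $g^{-1}\dot g=-K$ exists for all time and converges smoothly to $h_b$ \cite{Don85,Sim88}. Along it, $d_\infty(g_t,h_b)$ does not increase, and
\begin{equation}\label{flow}
(\partial_t-\Delta)|K|\le0,\qquad \tfrac{d}{dt}\cM=-\|K\|^2,\qquad \tfrac d{dt}\|K\|^2=-2\|\dbar K\|^2 .
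\end{equation}
Hence $\sup|K_{t+1}|\le C\|K_t\|_{L^1}$. In a moving unitary gauge, the operator $\dbar$ has velocity of norm $\frac12|\dbar K|$. Holomorphic sections of $E(k)$ satisfy $(\partial_t-\Delta)\log|s|^2\le C$.

We often use the Remez inequalities. If $f$ ranges over a finite dimensional space of holomorphic functions near a compact set, there is a $d$ such that, for balls $B(y,r')\subset B(x,r)$ in that set and for $\theta>0$,
\begin{equation}\label{remez}
\sup_{B(y,r')}|f|\ge c\Big(\frac{r'}r\Big)^d\sup_{B(x,r)}|f|,\qquad
\mathrm{vol}\Big\{z\in B(x,r):|f(z)|<\theta\sup_{B(x,r)}|f|\Big\}\le C\theta^{1/d}r^{2n}.
\end{equation}

\subsection{Energy and cones}
If $\Lambda\Theta=0$ on a ball, then $\mathsf e(r):=e^{Cr^2}r^{4-2n}\int_{B(x,r)}|\Theta|^2$ is nondecreasing, and its increments control the radial part of $\Theta$ \cite{Pri83}.

\begin{lemma}\label{lem:morrey}
Suppose $|K_h|\le C_0$. On any ball of a fixed small radius there is a metric $\hat h$ with $\Lambda\Theta_{\hat h}=0$, $C^{-1}h\le\hat h\le Ch$ and $\int|\Theta_{\hat h}|^2\le C$. Moreover, $\int_{B(x,r)}|\Theta_h|^2\le Cr^{2n-4}$ for all $x$ and $r$.
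\end{lemma}
\begin{proof}
Let $h_1,h_2$ be uniformly equivalent metrics with bounded $\Lambda\Theta$ on $B(x,2r)$, and let $A$ be the difference of their connections. Since $\Delta\tr(h_1^{-1}h_2)\ge c|A|^2-C$, we have $\int_{B(x,3r/2)}|A|^2\le Cr^{2n-2}$. Integrate the identity $\tr\Theta_2^2-\tr\Theta_1^2=\dbar\tr(A\wedge(\Theta_1+\Theta_2))$ against $\chi^2\omega^{n-2}$, with $\chi$ a cutoff. After absorbing one term, this gives
\[
\int_{B(x,r)}|\Theta_2|^2\le C\int_{B(x,2r)}|\Theta_1|^2+Cr^{2n-4}.
\]
Let $\hat h$ solve the Dirichlet problem with boundary value $h$ on a larger ball \cite{Don92}. It is uniformly equivalent to $h$ by the maximum principle. Apply the inequality to $(h,\hat h)$, then use monotonicity for $\hat h$, and finally apply the inequality to $(\hat h,h)$ on $B(x,2r)$.
\end{proof}

\begin{theorem}\label{thm:cone}
Consider a sequence of rank $l$ Hermitian holomorphic bundles on a fixed ball, with $\Lambda\Theta=0$ and bounded energy. Let $x_\nu$ converge to an interior point, let $r_\nu\to0$, and suppose that $\mathsf e(Rr_\nu)-\mathsf e(r_\nu/R)\to0$ for all $R>1$. Then a subsequence of the connections, rescaled by $r_\nu$ at $x_\nu$, converges smoothly modulo gauge off a closed null set, and:
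\begin{enumerate}
\item The limit is a reflexive sheaf on $\C^n$. It is the pullback of $\bigoplus_\mu Q_\mu$ with the metrics $|z|^{2\mu}H_\mu$, where $(Q_\mu,H_\mu)$ is a polystable Hermite--Einstein sheaf of slope $\mu\in[0,1)$ on $\PP^{n-1}$.
\item Its holomorphic sections on a ball about $0$ are orthogonal sums of homogeneous sections. Those of degree $d\equiv\mu\pmod\Z$ form the space $H^0(Q_\mu(d-\mu))$. In particular, the degrees lie in $\frac1{l!}\Z_{\ge0}$.
\item $\lim\mathsf e(r_\nu)$ lies in a closed discrete set which depends only on $n$ and $l$.
\end{enumerate}
\end{theorem}

Compactness and extension are in \cite{Tia00,BS94}. Parts (1) and (2) are the description of cones in \cite[\S2]{CS20} and \cite[\S2]{CS21}, which uses only the vanishing of the radial curvature. For (3), the limiting energy measure is $|\Theta_\infty|^2$ plus a fixed multiple of an integral holomorphic cycle \cite{Tia00}. Both parts have constant mass ratio on the balls about $0$. For the cycle, this ratio is a fixed multiple of its Lelong number, an integer. For $|\Theta_\infty|^2$, it is a fixed multiple of $\sum_\mu\mathrm{disc}(Q_\mu)/\mathrm{rk}\,Q_\mu$, by the Chern--Weil formula of \cite[\S3]{SW15}.

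Holomorphic sections with bounded $L^2$ norm are locally bounded. They therefore subconverge to sections of the limit sheaf, and their $L^2$ norms on smaller balls converge.

\subsection{Fubini--Study metrics}
Take $k$ large, and fix a metric on $\cO_X(1)$ with Chern form $\omega$. For a basis $\xi=(\xi_i)$ of $H^0(E_b(k))$, let $\xi_I\in H^0(D(mk))$ be the $m$-fold wedge products, and set $\mathsf B_\xi:=\sum_I|\xi_I|^2$ and $\|\det\xi\|^2:=\int\mathsf B_\xi$. The basis defines a semipositive quotient metric on $E_b(k)$. Multiplying it by $\mathsf B_\xi^{1/m}$ gives a metric $\FS(\xi)$ on $E_b$ with determinant $h_D$, for which
\begin{equation}\label{fs}
|\xi_i|^2\le\mathsf B_\xi^{1/m},\qquad |K|\le C(C+\Delta\log\mathsf B_\xi).
\end{equation}

We recall the relation between energies and resultants; see \cite[\S4.3]{BGS94} and \cite{Zha96}. Let $\sigma^0,\dots,\sigma^d$ be base point free tuples of sections of line bundles on a projective $d$-fold. The resultant of the linear combinations $c^j\cdot\sigma^j$ is a polynomial $R$ in the $c^j$. Up to an additive constant, the mixed Monge--Amp\`ere energy of the metrics defined by the $\sigma^j$ is the mean of $\log|R(c)|$ over a product of spheres. This mean differs from $\log|R|$, where $|R|$ denotes the largest modulus of a coefficient, by an amount bounded in terms of the degree and the number of variables.

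We use two resultants, each involving $n-1$ copies of the homogeneous coordinates of $X$. The first, $R_1(\xi)$, is taken on $\PP(E_b(k))$ with $m+1$ copies of $\xi$. The second, $R_2(\xi)$, is taken on $X$ with two copies of $(\xi_I)$. Under a variation $w$ of the quotient metric, the two energies vary by constant multiples of
\[
\int_X(\tr(w\Theta)+\tr w\tr\Theta)\wedge\omega_{\FS}^{n-1}\quad\text{and}\quad\int_X\tr w\tr\Theta\wedge\omega_{\FS}^{n-1}.
\]
Replacing $\omega_{\FS}$ by $\omega$ changes differences of energies by $O(1)$, since the change is the integral of a fixed potential against measures of bounded mass. The variation of $\cM$ is a combination of these two expressions. Hence there are constants $\alpha_1,\alpha_2$, independent of $\omega$, such that
\begin{equation}\label{chow}
\cM(\FS(\xi))=\alpha_1\log|R_1(\xi)|-\alpha_2\log|R_2(\xi)|+\mathrm{const}(b)+O(1).
\end{equation}

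\begin{proposition}\label{prop:basis}
For $k$ large and fixed, every $L^2(h_b)$-orthonormal basis $\xi$ satisfies
\[
\sup|\xi_i|_{h_b}\le C,\qquad C^{-1}\le\|\det\xi\|\le C,\qquad \cM(\FS(\xi))\le C .
\]
\end{proposition}
\begin{proof}
The first bound is the mean value inequality. Any sequence $(E_b,h_b)$ subconverges to a polystable reflexive sheaf $G$ with determinant $D$ and bounded discriminant. Such sheaves form a bounded family \cite{Mar81}. So there is a uniform $k'$ such that $G(k')$ is globally generated and $h^0(G(k))\le h^0(E_b(k))+Ck^{n-2}$ for $k\ge k'$. The bases subconverge to an orthonormal basis of a subspace $W\subset H^0(G(k))$ of codimension at most $Ck^{n-2}$.

Suppose $W$ does not generate $G(k)$ at the generic point of a prime divisor $Y$. Then some $s\in H^0(G(k'))$ has the property that $Ps\notin W$ for every form $P$ of degree $k-k'$ which is nonzero on $Y$. This forces $\operatorname{codim}W\ge\binom{k-k'+n-1}{n-1}$, which is impossible for large $k$.

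Thus the limits of the $\xi_I$ have base locus of codimension at least two, and their resultant is nonzero. It follows that $\|\det\xi\|$ and $|R_2(\xi)|$ are bounded above and below, and that $\|\log\mathsf B_\xi\|_{L^1}\le C$. The energy attached to $R_2$ is a negative multiple of $\int\sqrt{-1}\partial\log\mathsf B_\xi\wedge\dbar\log\mathsf B_\xi\wedge\omega_{\FS}^{n-1}$ plus bounded terms, so $\|\nabla\log\mathsf B_\xi\|\le C$.

The endomorphism $\sum\xi_i\otimes\xi_i^{*}$ of $(E_b,h_b)$ is bounded and has determinant $\mathsf B_\xi$. Hence $w:=\log(h_b^{-1}\FS(\xi))$ satisfies $|w|\le C(C-\log\mathsf B_\xi)$. By convexity and \eqref{fs},
\[
\cM(\FS(\xi))\le\int\tr(K_{\FS(\xi)}w)\le C\int(C-\log\mathsf B_\xi)(C+\Delta\log\mathsf B_\xi)\le C.\qedhere
\]
\end{proof}

We fix such a $k$. After shrinking $T$, the spaces $H^0(E_b(k))$ have a basis which is algebraic in $b$, and $R_1,R_2$ are algebraic in $(b,\xi)$, all over $k_0$.

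\subsection{Robinson fields}
A \emph{scale} is a sequence $L_\nu\to\infty$ together with a nonprincipal ultrafilter on $\mathbb N$. We put $\e=e^{-L}$ and suppress the index $\nu$. Limits are taken along the ultrafilter, and assertions about sequences are meant for almost all $\nu$. To apply a compactness theorem, we pass to a subsequence on which the countably many limits in question are ordinary limits.

A sequence of complex numbers is \emph{moderate} if it is $O(\e^{-A})$ for some $A$, and \emph{negligible} if it is $O(\e^{A})$ for all $A$. Moderate sequences modulo negligible ones form a field $\K$, with absolute value $\lim|z|^{1/L}$. It is algebraically closed and spherically complete \cite{Lux76}. Its value group is $\R_{>0}$, and its residue field $\ti\K\supset\C$ has the cardinality of the continuum. Moderate sequences of points of an affine variety, and all sequences in $X$, define $\K$-points. Every $\K$-point arises in this way, by the \L ojasiewicz inequality.

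\begin{lemma}\label{lem:iso}
Let $\K,\K'$ be the fields of two scales. Every isometric isomorphism between countable subfields extends to an isometric isomorphism $\K\to\K'$.
\end{lemma}
\begin{proof}
On each side, adjoin lifts of a transcendence basis of the residue field extension. Also adjoin elements whose absolute values form a chosen $\mathbb Q$-basis of $\R_{>0}$ modulo the divisible hull of the given value group. The new elements are algebraically independent and generate a Gauss extension, so the isomorphism extends. It extends further to the algebraic closures. Now $\K$ and $\K'$ are maximal immediate extensions, and these are unique in residue characteristic zero \cite{Kap42}.
\end{proof}

\begin{definition}
A \emph{realization} consists of a scale, a K\"ahler form in $c_1(\cO_X(1))$, and a moderate sequence $b\in T$. Two realizations are \emph{matched} if their fields are identified by an isometry over $k_0$ under which they define the same point $b\in T(\K)$.

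Let $\xi$ be a basis of $H^0(X_\K,E_b(k))$, represented by a sequence of bases. A sequence of metrics $h$ on $E_b$ is \emph{controlled by $\xi$} if
\[
|K_h|\le C,\qquad \sup|\xi_i|_h\le e^{o(L)},\qquad \|\det\xi\|=e^{o(L)}.
\]
\end{definition}

By a \emph{tensor bundle} we mean a bundle obtained from $E$ by duals, tensor products and exterior powers. Since $\xi$ generates $E(k)$ and $E^*=\Lambda^{m-1}E\otimes D^{-1}$, algebraic sections of tensor bundles have moderate norms in a controlled metric.

\begin{lemma}\label{lem:gap}
For a controlled metric, the first nonzero eigenvalue of $\dbar^*\dbar$ on $\End E$ is not negligible.
\end{lemma}
\begin{proof}
It suffices to treat the trace-free part. Choose a fiberwise exact sequence $0\to\End_0\cE\to\cO(d)^{p}\to\cO(d')^{p'}$. Suppose $\|u\|=1$ and $\|\dbar u\|$ is negligible. The image of $u$ in $\cO(d)^p$ is moderate and not negligible, and lies at negligible $L^2$ distance from a holomorphic section. That section defines a nonzero element of $H^0(X_\K,\End_0E_b)$. But this space vanishes, because all the bundles in the family are simple.
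\end{proof}

\section{Norms on Small Balls}\label{sec:local}

Let $h$ be controlled by $\xi$, let $F$ be a tensor bundle of rank $l$, and let $x\in X(\K)$. A \emph{chart} is the complement $U$ of a hypersurface section, with \'etale coordinates $z_1,\dots,z_n$ and trivializations of $D$ and $\cO(1)$, all over $k_0$. Any two complex points lie in a common chart. Choose a chart containing the limit of the sequence $x$, and center the coordinates at $x$.

We call a section of $F$ over $U_\K$ \emph{regular}. For such a section and for $a>0$, put
\[
\|s\|_a:=\lim\Big(\sup_{B(x,\e^a)}|s|_h\Big)^{1/L}.
\]
For a regular function with Taylor series $\sum f_\alpha z^\alpha$, the same limit is the Gauss norm $|f|_a=\max|f_\alpha|e^{-a|\alpha|}$.

\begin{theorem}\label{thm:local}
Let $h,h'$ be metrics in two matched realizations which are controlled by the same basis. Then, in a common chart, $\|s\|_a=\|s\|'_a$ for all $x\in X(\K)$, all $a>0$ and all regular $s$.
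\end{theorem}

By Lemma~\ref{lem:morrey} we may assume that $\Lambda\Theta_h=0$ on a fixed ball around the limit of $x$. The determinant of $h$ stays bounded above and below.

A \emph{frame} is a tuple $s_1,\dots,s_l$ of regular sections with determinant $q\ne0$. Write $q_i(s)$ for the determinant with $s_i$ replaced by $s$, so that $qs=\sum q_i(s)s_i$. The frame is \emph{$\eta$-orthonormal at $a$} if $\|s_i\|_a\le1$ and $|q|_a\ge e^{-\eta}$; for $\eta=0$ we call it \emph{orthonormal}. In that case,
\begin{equation}\label{cramer}
\max_i|q_i(s)|_a\le\|s\|_a\le e^{\eta}\max_i|q_i(s)|_a .
\end{equation}
The first inequality is Hadamard's. The second uses the identity $\|qs\|_a=|q|_a\|s\|_a$, proved in Lemma~\ref{lem:frames}.

Choose $I$ with $\|\xi_I\|=e^{o(L)}$. The sections $\xi_i$, $i\in I$, induce a frame $(e_i)$ of $F$, which we call the \emph{initial frame}; for duals we use $E^*\cong\Lambda^{m-1}E$. By \eqref{remez}, it is $Ca$-orthonormal at every $a>0$.

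\subsection{Necks and frames}
The function $a\mapsto\lim\mathsf e(\e^a)$ is monotone and bounded. At a point of continuity, Theorem~\ref{thm:cone} applies to all radii $\e^{a+o(1)}$. By part (3) of that theorem there are only finitely many discontinuities. We call the complementary open intervals \emph{necks}.

Let $I(r)$ be the root mean square of $|s|$ on $B(x,r)$. A \emph{blow-up of $s$ at $a$} is a limit of $s/I(\e^a)$ on the cone at radius $\e^a$.

\begin{lemma}\label{lem:three}
Let $s\ne0$ be regular, and let $a$ lie in a neck.
\begin{enumerate}
\item If $[a-\eta,a]$ lies in the neck and $\|s\|_{a-\eta}\le e^{d\eta}\|s\|_a$, then $s$ has a nonzero blow-up on all of $\C^n$, with components of degree at most $d$.
\item If $\log\|s\|_a$ has derivative $-d$ at $a$, then this blow-up is homogeneous of degree $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $N(r)=\log_2(I(2r)/I(r))$, and fix $\gamma\notin\frac1{l!}\Z$. For radii corresponding to a compact part of the neck, we claim that $N(2r)\le\gamma$ implies $N(r)\le\gamma$. Otherwise $s/I(2r)$ subconverges to a nonzero section on the ball of radius $4$ in a cone, with $N(2)\le\gamma\le N(1)$. On a cone $I(r)^2=\sum c_dr^{2d}$ with $c_d\ge0$, so this section must be homogeneous of degree $\gamma$. That is impossible.

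Fix $j\ge1$. If $\lim N(2^j\e^a)>\gamma$, then $N>\gamma$ at the larger dyadic radii, so $\|s\|_{a-\eta}\ge e^{\gamma\eta}\|s\|_a$. In case (1) we conclude that $\lim N(2^j\e^a)\le d$ for $j\ge1$, and hence for all $j\in\Z$. This proves (1). If $\lim N(2^j\e^a)<\gamma$ for some $j$, then $N\le\gamma$ at the smaller dyadic radii, so $\|s\|_{a+\eta}\ge e^{-\gamma\eta}\|s\|_a$ for small $\eta$. In case (2), letting $\eta\to0$ in both arguments gives $\lim N(2^j\e^a)=d$ for all $j$.
\end{proof}

\begin{lemma}\label{lem:frames}
There is an orthonormal frame at every point of a neck. For all $a_0>0$ and $\eta>0$, some frame is $\eta$-orthonormal at all $a$ near $a_0$. For $s\ne0$ regular, $\log\|s\|_a$ is continuous on $(0,\infty)$ and locally Lipschitz on the necks. Finally, $\|fs\|_a=|f|_a\|s\|_a$.
\end{lemma}
\begin{proof}
Let $[a-\theta,a]$ lie in a neck. Consider the sections $\sum P_ie_i$, where the $P_i$ are polynomials in $z$ of degree at most $d$. They satisfy $e^{-Ca}\max|P_i|_a\le\|\sum P_ie_i\|_a\le\max|P_i|_a$, and likewise at $a-\theta$. By Lemma~\ref{lem:three}, an $L^2(B(x,\e^a))$-orthonormal basis of this space blows up to $l\binom{d+n}n$ independent sections with degrees at most $d':=d+Ca/\theta$.

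The top degree parts of the elements of their span generate subsheaves of the $Q_\mu$. A subsheaf of rank $p$ of a semistable sheaf of slope $j\ge0$ on $\PP^{n-1}$ has at most $p(j+C)^{n-1}/(n-1)!$ independent sections, by the Le Potier--Simpson estimate \cite[\S3.3]{HL10}. If the total rank of our subsheaves were less than $l$, summing over the degrees would give
\[
l\binom{d+n}n\le(l-1)\frac{(d'+C)^n}{n!}.
\]
This fails once $d$ is large in terms of $a/\theta$. So $l$ of the blow-ups have nonzero determinant, and they come from an orthonormal frame. The identity $\|fs\|_a=|f|_a\|s\|_a$ holds on necks, since the product of two nonzero blow-ups is nonzero.

Now fix $a_0>0$. We can use the same $d$ for all $a<a_0$ close to $a_0$, and for all $a$ close to $a_0$ if $a_0$ is in a neck. For these frames, $q$ and the $q_i(s)$ lie in a fixed finite dimensional space. So for $a'>a$ the frame chosen at $a$ is $C(a'-a)$-orthonormal at $a'$, and
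\[
\|s\|_a\ge\|s\|_{a'}\ge\max|q_i(s)|_{a'}\ge e^{-C_s(a'-a)}\|s\|_a
\]
by \eqref{remez} and \eqref{cramer}. The remaining assertions follow.
\end{proof}

Thus $\|\cdot\|_a$ extends to a norm on rational sections. The next lemma is a non-Archimedean form of Hartogs' theorem.

\begin{lemma}\label{lem:hartogs}
Let $a_0$ lie in a neck, and let $\beta$ be a rational section. Suppose that for each $j=1,\dots,n$ there are a regular section $\tau_j$ and a nonzero polynomial $P_j\in\K[z]$, not involving $z_j$, with $\|\beta-\tau_j/P_j\|_{a_0}<\|\beta\|_{a_0}$. Then $\|\beta\|_a$ is nonincreasing near $a_0$.
\end{lemma}
\begin{proof}
The hypothesis persists near $a_0$. Take a nearby $a$ at which all $\log\|\tau_j\|_a$ and $\log|P_j|_a$ are differentiable. Multiply each pair $(\tau_j,P_j)$ by a constant so that $P_j$ has root mean square $1$ on $B(x,\e^a)$. Then multiply $\beta$ and all $\tau_j$ by one constant, so that the largest root mean square of a $\tau_j$ is $1$. By hypothesis $P_i\tau_j-P_j\tau_i\to0$ on this ball.

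The quotients $\tau_j^\infty/P_j^\infty$ of the limits therefore define a single nonzero meromorphic section of the cone. The polynomials $P_j^\infty$ have no common factor, since $P_j^\infty$ does not involve the $j$-th variable. By reflexivity the section is holomorphic. By Lemma~\ref{lem:three} it is homogeneous of degree $-\frac d{da}\log\|\beta\|_a$, so this number is nonnegative. This holds for almost all $a$ near $a_0$, and $\log\|\beta\|_a$ is Lipschitz there.
\end{proof}

\subsection{Comparison of two limits}
Fix $a$ in a neck and put $\zeta=z/\e^a$. The function field of $X_\K$, with the absolute value $|\cdot|_a$, has residue field $\ti\K(\zeta)$. The rational sections of norm $\le1$, modulo those of norm $<1$, form an $l$-dimensional space over this field. Let $M(F)$ be the $\ti\K[\zeta]$-submodule which comes from regular sections. Put $A_j=\ti\K(\zeta_i:i\ne j)[\zeta_j]$ and $M_j(F)=A_j\cdot M(F)$.

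\begin{lemma}\label{lem:euclid}
For each $j$ there is an orthonormal frame at $a$ whose reduced determinant $\ti q$ does not involve $\zeta_j$. Its reduction is a basis of $M_j(F)$ over $A_j$.
\end{lemma}
\begin{proof}
Let $\Bbbk=\K(\zeta_i:i\ne j)$ with the Gauss norm. We may use frames with coefficients in $\Bbbk$, and clear denominators at the end. Regular functions embed by their Taylor series in the Tate algebra $\mathcal T=\widehat\Bbbk\langle\zeta_j\rangle$. Choose an orthonormal frame for which $d=\deg_{\zeta_j}\ti q$ is minimal.

For $s$ regular, Weierstrass division gives $q_i(s)=G_iq+P_i$, with $G_i\in\mathcal T$ and $P_i$ a polynomial of degree less than $d$. Suppose some $P_i\ne0$. Approximate each $G_i$ closely by $G_i'\in\Bbbk[\zeta_j]$, and put $s'=s-\sum G_i's_i$. Choose $i$ with $|P_i|_a$ maximal, and replace $s_i$ by a scalar multiple of $s'$ of norm $1$. By \eqref{cramer} the new frame is orthonormal. Its reduced determinant has degree less than $d$, a contradiction.

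So every regular section is a $\mathcal T$-linear combination of the $s_i$, and $q$ divides in $\mathcal T$ the determinant of every frame. Since $F$ is locally free on $U_\K$, these determinants generate the unit ideal. Thus $q$ is a unit, and $d=0$. The last assertion follows from Cramer's rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\iota_p$ be the identity of $\Lambda^pF$, and let $\delta_p(a)$ be the logarithm of its operator norm from $\|\cdot\|_a$ to $\|\cdot\|'_a$. Then $\delta_0=\delta_l=0$. By Lemma~\ref{lem:frames} and \eqref{cramer}, the operator norm of any rational endomorphism is continuous in $a$. Set
\[
\delta(a):=\max_{0<p<l}\frac{\delta_p(a)}{p(l-p)} .
\]
The initial frame is common to $h$ and $h'$, so $\delta(a)\le Ca$. We show that $\delta$ is nonincreasing near every $a$ at which it is positive, with finitely many exceptions. It follows that $\delta\le0$, so $\|\cdot\|'_a\le\|\cdot\|_a$, and symmetry finishes the proof.

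Let $a$ lie in a neck for both metrics on all the bundles $\Lambda^pF$ and their duals. Both norms on $F$ have orthonormal frames, so by the theory of elementary divisors they have a common orthogonal basis. Hence $\delta_p=\mu_1+\dots+\mu_p$, where $\mu_1\ge\dots\ge\mu_l$ are the logarithms of the ratios of the two norms on this basis. Let $p$ attain the maximum $\delta(a)>0$. As $p(l-p)$ is strictly concave, $2\delta_p>\delta_{p-1}+\delta_{p+1}$, that is, $\mu_p>\mu_{p+1}$. After scaling $\iota_p$ to have norm $1$, its reduction therefore has rank one, say $\ti\iota_p=\ti\alpha\otimes\ti\beta$.

In the frames of Lemma~\ref{lem:euclid}, Cramer's rule shows that the matrix of $\ti\iota_p$ has entries in $A_j$. Thus $\ti\iota_p\in M_j(\Lambda^pF^*)\otimes M'_j(\Lambda^pF)$ for all $j$. Every irreducible $f\in\ti\K[\zeta]$ remains prime in some $A_j$. So the localizations at $f$ of $M(\Lambda^pF^*)$ and $M'(\Lambda^pF)$ are lattices, and the corresponding orders of vanishing satisfy
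\[
\mathrm{ord}_f\ti\alpha+\mathrm{ord}_f\ti\beta\ge0 .
\]
Only finitely many of these orders are nonzero. Since $\ti\K[\zeta]$ is factorial, we can move a rational function from one factor to the other so that $\mathrm{ord}_f\ti\beta=0$ for all $f$. Then $\ti\alpha\in M_j(\Lambda^pF^*)$ and $\ti\beta\in M_j'(\Lambda^pF)$ for all $j$.

Lift $\ti\alpha,\ti\beta$ to rational sections $\alpha,\beta$. By Lemma~\ref{lem:hartogs}, both $\|\alpha\|_{a'}$ and $\|\beta\|'_{a'}$ are nonincreasing for $a'$ near $a$. The operator norm of $\iota_p-\alpha\otimes\beta$ is smaller than that of $\iota_p$ at $a$, and hence near $a$. So the norm of $\iota_p$ equals $\|\alpha\|_{a'}\|\beta\|'_{a'}$ near $a$, and $\delta_p$ is nonincreasing there. This holds for every $p$ attaining the maximum.
\end{proof}

\subsection{The smallest scales}
Call $a>0$ \emph{flat} at $x$ if some frame satisfies $\|s_i\|_a\le1$ and $|q(x)|=1$. Then $|q|=e^{o(L)}$ uniformly on $B(x,\e^{a'})$ for every $a'>a$, and
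\begin{equation}\label{point}
\lim|s(x)|_h^{1/L}=\max_i|q_i(s)(x)| .
\end{equation}
Let $\varrho(x)$ be the supremum of the $r\le1$ such that $|\Theta_h|\le r^{-2}$ on $B(x,r)$.

\begin{lemma}\label{lem:flat}
All large $a$ are flat at $x$. If $h=h_b$ and $F=E$, the infimum of the flat $a$ equals $\lim L^{-1}\log(1/\varrho(x))$.
\end{lemma}
\begin{proof}
Take a frame with $q(x)\ne0$. Then $|q|_a=|q(x)|$ for large $a$. For combinations $s=\sum c_is_i$ with constant coefficients, $\|s\|_a/\max|c_i|$ stays between two positive constants as $a\to\infty$. The last neck is unbounded, so for large $a$ Lemma~\ref{lem:three}(1) applies to all such $s$ with some $d<1/l!$. Their blow-ups have degree zero. They are sections of a Hermite--Einstein sheaf of slope zero, and so are parallel. An orthonormal basis of the constant combinations thus blows up to a pointwise orthonormal frame. Hence $a$ is flat.

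If $a$ is flat, the same argument applies at every neck point $a'>a$. The resulting frame is bounded on $B(x,2\e^{a'})$, and its determinant converges uniformly to a nonzero constant. So $h_b$ is uniformly equivalent to a flat metric on this ball. The interior estimate \cite[Proposition~1]{BS94} and elliptic regularity give $\varrho(x)\ge c\e^{a'}$.

Conversely, bounded curvature provides a holomorphic frame on $B(x,c\varrho(x))$ whose Gram matrix is bounded above and below. On $U\times T$ the bundle $\cE$ is a direct summand of a trivial bundle. So this frame is a combination of algebraic generators with moderate holomorphic coefficients. If $\e^a\le\e^\theta\varrho(x)$ for some $\theta>0$, replacing the coefficients by Taylor polynomials of high order shows that $a$ is flat.
\end{proof}

We need uniform versions of these results. Cover $X$ by compact subsets of finitely many charts. For each $d$, fix generators over $k_0$ of the $\C[T]$-module of global sections of $F(d)$ on $X\times T$. A \emph{fraction} is an expression $v=\tau/f$, where $f\in H^0(\cO_X(d))$ is nonzero and $\tau$ is a linear combination of these generators. It has \emph{complexity at most $N$} if $d\le N$, $\|f\|=1$, and the coefficients of $\tau$ are at most $\e^{-N}$. Regular sections are written with $f$ a power of the equation of $X\setminus U$.

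\begin{corollary}\label{cor:uniform}
Let $\eta>0$. The following hold for all $x\in X$ simultaneously.
\begin{enumerate}
\item For some $N$, there is a frame of complexity at most $N$ with $|s_i|\le1$ and $|q|\ge\e^\eta$ on $B(x,\e^N)$.
\item Given $0<a_1<a_2$, there is an $N$ such that for each $r\in[\e^{a_2},\e^{a_1}]$ some frame of complexity at most $N$ has $\sup_{B(x,r)}|s_i|\le1$ and $\sup_{B(x,r)}|q|\ge\e^\eta$.
\item Given $a,A,N>0$, every numerator $\tau$ of complexity at most $N$ satisfies $|\tau|+\e^A\ge\e^\eta\sup_B|\tau|$ on nine tenths of $B=B(x,10\e^a)$.
\end{enumerate}
\end{corollary}
\begin{proof}
If a statement fails, choose a counterexample for each index $\nu$, with $N\to\infty$ in (1) and (2). Apply Lemma~\ref{lem:flat}, respectively Lemma~\ref{lem:frames}, at the resulting point of $X(\K)$ to get a contradiction. For (3), take a nearly orthonormal frame, and apply Hadamard's inequality pointwise together with \eqref{cramer} and \eqref{remez} for the $q_i(\tau)$.
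\end{proof}

\section{The Heat Flow and Small Eigenvalues}\label{sec:flow}

\subsection{Integrality of the degree}
An almost parallel endomorphism defines a subbundle away from a small set. We show that the degree of this subbundle is almost an integer, with an error quadratic in the gradient.

\begin{proposition}\label{prop:degree}
Given $C_0,\theta>0$, there are $c_0,C>0$ with the following property. Let $h$ be a metric on some $E_b$ with $|K|\le C_0$ and $\|K\|\le c_0$. If $u$ is a self-adjoint endomorphism with $|u|+|\nabla^*\nabla u|\le C_0$, then
\[
\Big|\int_X\tr(Ku)\Big|\le\theta\|K\|+C\|\nabla u\|^2 .
\]
\end{proposition}
\begin{proof}
We may assume that $\lambda:=\|\nabla u\|^2$ is small. We first claim that
\begin{equation}\label{morrey}
\int_{B(x,r)}|\Theta|^2+|\nabla u|^4\le Cr^{2n-4}.
\end{equation}
The curvature term is Lemma~\ref{lem:morrey}. Caccioppoli's inequality gives $\int_{B(x,2r)}|\nabla u|^2\le Cr^{2n-2}$. With $\chi$ a cutoff on this ball, integration by parts and the Weitzenb\"ock formula for $\chi^2\nabla u$ give
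\[
\int\chi^4|\nabla u|^4\le C\int\chi^4|\nabla^2u|^2+Cr^{2n-4}\le C\int\chi^4(|\Theta||\nabla u|^2+|\Theta|^2)+Cr^{2n-4}.
\]
This proves the claim.

Let $\mu_1\ge\dots\ge\mu_m$ be the eigenvalues of $u$, with means $\bar\mu_i$. Then $\|\mu_i-\bar\mu_i\|_{W^{1,2}}^2\le C\lambda$. Fix a small $\theta'>0$. For each $p$ with $\bar\mu_p-\bar\mu_{p+1}\ge\theta'$, set $\pi_p=f_p(u)$. Here $f_p$ is a smooth function with values in $[0,1]$ and derivatives bounded in terms of $\theta'$, equal to $0$ below $\bar\mu_{p+1}+\theta'/3$ and to $1$ above $\bar\mu_p-\theta'/3$. If $\theta'$, and then $\lambda$, are small, $u$ is within $\theta$ of $\bar\mu_m+\sum(\bar\mu_p-\bar\mu_{p+1})\pi_p$ in $L^2$. As $\tr K=0$, it suffices to prove $|\int\tr(K\pi)|\le C\lambda$ for $\pi=\pi_p$.

Put $\phi=\frac3{\theta'}\max|\mu_i-\bar\mu_i|$. On $\Omega=\{\phi<1\}$, the endomorphism $\pi$ is the projection onto a smooth subbundle of rank $p$. Its first Chern form is the restriction of the smooth form $\gamma=\frac{\sqrt{-1}}{2\pi}\tr(\pi\Theta+\pi\nabla\pi\wedge\nabla\pi)$. We have $|\gamma|\le C(|\Theta|+|\nabla u|^2)$ and
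\[
\int_X\gamma\wedge\omega^{n-1}=\frac pm\deg E+c_n\int_X\tr(K\pi)+O(\lambda),
\]
with $c_n>0$. The first term on the right lies in $\frac1m\Z$, and the second is small. So it is enough to show that the left side is within $C\lambda$ of an integer. For this we pass to a generic $3$-skeleton of variable mesh, in the manner of Federer and Fleming.

Fix a small $\kappa>0$, and call a ball \emph{heavy} if the mean of $\phi$ on it is at least $\kappa$. Heavy balls have small radius, since $\|\phi\|^2\le C\lambda$. For small $r_*>0$, define
\[
r(x):=\max\Big\{r_*,\ \sup_{B(y,t)\text{ heavy}}\big(t-10^{-3}d(x,y)\big)\Big\}.
\]
This function is $10^{-3}$-Lipschitz, and $B(x,100r(x))$ is never heavy. Let $Z$ be the closure of the union of the balls $B(y,2000t)$ with $B(y,t)$ heavy. If $r(x)>r_*$, then $B(x,100r(x))\subset Z$.

The maximal function of $\phi$ is at least $c\kappa$ on $Z$. The maximal operator is bounded on $W^{1,2}$ \cite{Kin97}, so working in charts we find a continuous $\psi$ with $\psi\ge1$ on $Z$ and $\|\psi\|^2_{W^{1,2}}\le C\lambda$. By \eqref{morrey} and the Fefferman--Phong inequality \cite{Fef83}, $\int|\Theta|\psi^2\le C\|\psi\|^2_{W^{1,2}}$. The neighborhood $Z'=\{\psi>1/2\}$ of $Z$ therefore satisfies
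\begin{equation}\label{small}
\int_{Z'}|\gamma|\le C\lambda .
\end{equation}

Cover $X$ by balls $B_\alpha=B(x_\alpha,r_\alpha)$, $r_\alpha=r(x_\alpha)$, such that the $\frac15B_\alpha$ are disjoint. The balls $100B_\alpha$ have bounded overlap. Let $\chi_\alpha$ be a partition of unity subordinate to the $2B_\alpha$, with $|d\chi_\alpha|\le C/r_\alpha$, and let $\mathcal N$ be the nerve of the latter cover. Choose points $y_\alpha\in B_\alpha$ independently and uniformly at random. Define $\Psi\colon\mathcal N\to X$ by interpolating linearly between the $y_\alpha$ in a Euclidean embedding, and projecting back to $X$.

Let $S$ be a simplex of dimension at most $3$ with vertex $\alpha$. The image of any point of $S$ has probability density at most $Cr_\alpha^{-2n}$, supported in $100B_\alpha$. So the expectation of $\|\phi\circ\Psi\|_{L^1(S)}$ is at most $C\kappa$, and by \eqref{morrey} that of $\|\nabla(\phi\circ\Psi)\|^4_{L^4(S)}$ is at most $C$. These constants do not depend on $\kappa$. Since $W^{1,4}(S)$ embeds compactly in $C^0(S)$, the probability that $\Psi(S)\not\subset\Omega$ tends to $0$ with $\kappa$. If $S$ is a triangle, the inequality
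\begin{equation}\label{triangle}
\Big|\int_S\Psi^*\gamma\Big|\le\kappa^{-1}r_\alpha^{2-2n}\int_{100B_\alpha}|\gamma|
\end{equation}
fails with probability at most $C\kappa$. Each of these events is independent of all but a bounded number of the others. For small $\kappa$, the Lov\'asz local lemma \cite{EL75} gives points $y_\alpha$ for which $\Psi$ maps the $3$-skeleton into $\Omega$ and \eqref{triangle} always holds.

The integrals $\gamma_{\alpha\alpha'\alpha''}$ of $\Psi^*\gamma$ over oriented triangles now form a cocycle. Its class is integral, since it is a Chern class on the $3$-skeleton, which has the same $H^2$ as $\mathcal N$. So the Whitney form
\[
\ti\gamma:=\sum\gamma_{\alpha\alpha'\alpha''}\,\chi_\alpha\,d\chi_{\alpha'}\wedge d\chi_{\alpha''}
\]
is closed, and $\int\ti\gamma\wedge\omega^{n-1}\in\Z$.

Let $\chi$ be a cutoff which is $1$ near $Z$ and is supported in $Z'$. For small $r_*$, \eqref{small} and \eqref{triangle} give $\int\chi(|\gamma|+|\ti\gamma|)\le C\lambda$. Near the support of $1-\chi$ we have $r(x)=r_*$. There, as $r_*\to0$, the maps $\Phi=\Psi\circ(\chi_\alpha)$ are uniformly Lipschitz and tend to the identity, so $\Phi^*\gamma\to\gamma$ weakly. Also $\ti\gamma-\Phi^*\gamma\to0$ uniformly there, because the two forms agree when $\gamma$ is a constant form on a flat space. Thus $|\int(\ti\gamma-\gamma)\wedge\omega^{n-1}|\le C\lambda+o(1)$, as required.
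\end{proof}

\begin{corollary}\label{cor:rate}
Given $C_0$, there are $c_0,C>0$ such that any heat flow starting with $|K|\le C_0$ and $\|K\|\le c_0$ satisfies, for $t\ge1$ and all $i$,
\[
\sup|K_t|\le C/t,\qquad \big|\min\{1,\lambda_i(g_t)\}^{1/2}-\min\{1,\lambda_i(h_b)\}^{1/2}\big|\le Ct^{-1/2}.
\]
\end{corollary}
\begin{proof}
Put $\lambda=\|\nabla K\|^2/\|K\|^2$. If $\lambda\le1/4$, let $u$ be the projection of $K/\|K\|$ to the eigenspaces of $\nabla^*\nabla$ with eigenvalue at most $1$. Then $\int\tr(Ku)\ge\frac34\|K\|$ and $\|\nabla u\|^2\le\lambda$. By \eqref{sup} and Proposition~\ref{prop:degree}, $\|K\|\le C\lambda$. This bound is trivial if $\lambda>1/4$. So $\frac d{dt}\|K\|\le-c\|K\|^2$, which gives the first estimate.

By \eqref{flow}, $\int_t^{2t}\|\dbar K\|^2\le Ct^{-2}$. Summing over dyadic intervals, $\int_t^\infty\|\dbar K\|\le Ct^{-1/2}$. In a unitary gauge, the operators $\dbar$ at times $t$ and $\infty$ thus differ by a form of $L^2$ norm $O(t^{-1/2})$. The second estimate follows from the min-max principle and \eqref{sup}.
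\end{proof}

\subsection{A selection principle}
For a controlled metric $g$, define
\[
\ell_i(g):=\lim L^{-1}\log\big(1/\min\{1,\lambda_i(g)\}\big),\qquad \mathsf n_g(a):=\#\{i:\ell_i(g)>a\}\quad(a\ge0).
\]
Then $\mathsf n_g$ is a bounded, nonincreasing, right continuous step function. Write $\mathsf n\prec\mathsf n'$ if $\mathsf n(a)<\mathsf n'(a)$ at the first $a$ where the two differ. This is a total order which refines the pointwise order.

\begin{theorem}\label{thm:select}
Suppose that $h=h_b$ and $g$ are controlled, possibly by different bases, and that $\cM(g)=o(L)$. Then either $d_\infty(g,h)=o(L)$, in which case $\mathsf n_g=\mathsf n_h$, or $\mathsf n_g\prec\mathsf n_h$.
\end{theorem}
\begin{proof}
Eigenvalues change by a factor of at most $e^{Cd_\infty}$ under a change of metric. Run the heat flow $g_t$ from $g$. Since $\int_0^\infty\|K\|^2=o(L)$, we reach $\|K\|\le c_0$ within a time, and a distance, which are $o(L)$. We may therefore assume that Corollary~\ref{cor:rate} applies from the start. Put $g(a)=g_{e^{aL}}$ and $\ell_i(a)=\ell_i(g(a))$. Then $d_\infty(g(a),g(a'))\le C|a-a'|L$, the finite $\ell_i$ are Lipschitz, and
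\begin{equation}\label{frozen}
\min\{\ell_i(a),a\}=\min\{\ell_i(h),a\}.
\end{equation}
We use the following fact, proved in Lemma~\ref{lem:rest} below: on a compact subinterval of $(0,\infty)$ where $\ell_i(a)\ne a$ for all $i$, the flow moves by $o(L)$.

Let $a_0$ be the supremum of the $a$ such that $d_\infty(g,g(a'))=o(L)$ for all $a'\le a$. By Lemma~\ref{lem:gap} and the bound $d_\infty(g_t,h)\le CL$, we have $\lambda_1(g_t)\ge\e^A$ for some $A$ and all $t$. Hence $\|K_t\|\le Ce^{-\e^At}$, and $d_\infty(g(A+1),h)\to0$. If $a_0=\infty$, the first alternative holds.

Suppose $a_0<\infty$. We have $\ell_i(a_0)=\ell_i(g)$ for all $i$. By \eqref{frozen} at $a_0$, the functions $\mathsf n_g$ and $\mathsf n_h$ agree on $[0,a_0)$. If $\ell_i(g)>a_0$, then \eqref{frozen} at a slightly larger $a$ gives $\ell_i(h)>a_0$. Finally, by the definition of $a_0$, there is an index $i$ with $\ell_i(a)=a$ for values $a>a_0$ arbitrarily close to $a_0$. For this index $\ell_i(g)=a_0$ by continuity, while $\ell_i(h)>a_0$ by \eqref{frozen}. So $\mathsf n_g(a_0)<\mathsf n_h(a_0)$.
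\end{proof}

\begin{lemma}\label{lem:rest}
With this notation, suppose that $0<a_1<a_2$ and that $\ell_i(a)\ne a$ for all $i$ and all $a\in[a_1,a_2]$. Then $d_\infty(g(a_1),g(a_2))=o(L)$.
\end{lemma}
\begin{proof}
There is a $c>0$ such that, for all $t\in[e^{a_1L},e^{a_2L}]$, no eigenvalue of $\dbar^*\dbar$ lies between $\e^c/t$ and $\e^{-c}/t$. Let $W$ be the sum of the eigenspaces below this gap. Let $\Pi$ and $\Pi'$ be the orthogonal projections onto $W$ and onto its space of adjoints.

For a unit vector $u\in W$, \eqref{bochner} gives $\|\dbar u^*\|^2=\|\partial u\|^2\le C/t$. So $u^*$ is within $C\e^{c/2}$ of $W$, and $\Pi-\Pi'\to0$. Taking adjoints changes the sign of $\langle[K,u],u\rangle$. Hence
\[
\tr(\Pi\,\mathrm{ad}K)=\tfrac12\tr((\Pi-\Pi')\,\mathrm{ad}K)=o(1/t).
\]
Summing \eqref{bochner} over an orthonormal basis of $W$, we conclude that $\|\nabla u\|^2=o(1/t)$ for all unit vectors $u\in W$. Apply Proposition~\ref{prop:degree} to the self-adjoint part of $\Pi K/\|\Pi K\|$, with $\theta$ arbitrarily small. This gives $\|\Pi K\|=o(1/t)$, uniformly in $t$.

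On the other hand, $\|K-\Pi K\|^2\le\e^ct\|\dbar K\|^2$. By \eqref{flow}, the integral of $\|K-\Pi K\|$ over a dyadic time interval is at most $C\e^{c/2}$. Thus $\int\|K\|\,dt=o(L)$ over the whole interval, and the same follows for $\int\sup|K|\,dt$.
\end{proof}

\section{Invariance of the Eigenvalue Exponents}\label{sec:transfer}

\begin{theorem}\label{thm:transfer}
Let $h,h'$ be metrics in two matched realizations which are controlled by the same basis $\xi$. Then $\ell_i(h)=\ell_i(h')$ for all $i$.
\end{theorem}

An isomorphism of fields does not act on smooth sections. We will replace an eigensection by fractions on a finite tree of balls, and express its energy by a recursion which is preserved by the isomorphism. In this section $F=\End E$.

\subsection{Invariant functions}
Let $k_1\subset\K$ be the field generated over $k_0$ by the coordinates of $b$ and $\xi$. Let $Y$ be a product of affine spaces and copies of $X$. Suppose that a sequence of functions $f\colon Y(\C)\to[0,\infty]$ is given in each of the two realizations.

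\begin{definition}
We call $f$ \emph{invariant} if, on moderate sequences, $|f|(y):=\lim f(y)^{1/L}$ defines the same function on $Y(\K)$ in both realizations, and if this function is preserved by all isometric automorphisms of $\K$ over $k_1$.
\end{definition}

The distance on $X$ is invariant. For $a>0$, so is $\sup_{B(x,10\e^a)}|\tau|$, as a function of $x$ and of the coefficients of a numerator $\tau$, and similarly for denominators. This is Theorem~\ref{thm:local}, applied to the given identification and to its compositions with automorphisms over $k_1$.

Invariance is preserved by sums and minima, by multiplication by invariant functions with finite nonzero limits, and by suprema over $X$. It is preserved by infima over an affine space, provided the function is infinite outside a ball of moderate radius. If $\Phi\colon[0,\infty]\to[0,\infty]$ is continuous, then $\Phi(f^{1/L})^L$ is invariant. This gives invariant cutoffs, which take prescribed values $0$, $1$ or $\infty$ on $\{f\le e^{aL}\}$ and on $\{f\ge e^{a'L}\}$, for $a<a'$.

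\begin{lemma}\label{lem:pack}
Let $f(y,x)\le1$ be invariant on $Y\times X$, and let $r=\e^a$, $a>0$. Then
\[
\mathcal S_rf(y):=\sup\Big\{\sum_{x\in\Gamma}f(y,x):\ \Gamma\subset X\text{ is $r$-separated}\Big\}
\]
is invariant.
\end{lemma}
\begin{proof}
First let $\varphi(y,z)\le C(1+|z|^2)^{-2}$ be invariant on $Y\times\mathbb A^1$ and measurable in $z$. Let $k_2\subset\K$ be the algebraic closure of $k_1(y)$, a countable field. We claim that
\begin{equation}\label{integral}
\lim\Big(\int_\C\varphi(y,z)\Big)^{1/L}=\sup_{z\in\K}|\varphi|(y,z)\dist(z,k_2)^2 .
\end{equation}
The right side is preserved by the identification and by automorphisms over $k_1$, so the integral is invariant.

If $|z'-z|<\dist(z,k_2)$, then $z$ and $z'$ have the same distance to each element of $k_2$. By Lemma~\ref{lem:iso} they are conjugate over $k_2$. So $\varphi^{1/L}$ converges uniformly to $|\varphi|(y,z)$ on the disc of radius $\e^\theta\dist(z,k_2)^L$ about $z$, for every $\theta>0$. This proves the inequality $\ge$.

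Conversely, suppose the integral is not negligible. After discarding immoderate $z$ and negligible values of $\varphi$, we have $O(L)$ dyadic level sets. One of them, say $S$, satisfies $\mathrm{area}(S)\inf_S\varphi\ge cL^{-1}\int\varphi$. Enumerate $k_2$ and choose representing sequences. There is a point $z\in S$ whose squared distance to each of the first $\lfloor L\rfloor$ of these is at least $\mathrm{area}(S)/4L$. This point gives the inequality $\le$.

Next, integration over $X$ preserves bounded invariant functions which are continuous in $x$. Indeed, the volume form of $X$ is comparable to $\sum p_i^*\omega_{\FS}^n$ for finitely many finite projections $p_i\colon X\to\PP^n$ over $k_0$. Summation over the fibers of the flat maps $p_i$ preserves invariance. In turn, $\omega_{\FS}^n$ is comparable to the sum, over the standard charts, of $\prod_j(1+|z_j|^2)^{-n-1}$ times Lebesgue measure. Now apply \eqref{integral} $n$ times.

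Finally, partitioning $X$ into cells of size $r$ shows that $\mathcal S_rf(y)$ is comparable to
\[
r^{-2n}\int_X\sup_{x'\in X}f(y,x')\big(1+d(x,x')/r\big)^{-2n-1}\,dV(x).\qedhere
\]
\end{proof}

\subsection{A discrete energy}
For a fraction $v=\tau/f$ and a ball $B$, put $\|v\|_B=\sup_B|\tau|/\sup_B|f|$. A difference of two fractions is written over the product of the denominators.

Fix $\ell>0$ and a small $\eta>0$. We choose further constants in the following order.
\begin{itemize}
\item $N_1$ is given by Corollary~\ref{cor:uniform}(1) for $h$.
\item $N_2$ is given by Corollary~\ref{cor:uniform}(2) for $h$ and the interval $[\eta/2,N_1+2]$.
\item $\delta\in(0,\eta/10)$ satisfies $d\delta\le\eta$, where $d$ is an exponent in \eqref{remez} for the determinants of frames of complexity at most $N_2$.
\item $r_0=1$ and $r_j=\e^{\eta+(j-1)\delta}$ for $1\le j\le J$, where $J$ is the first index with $r_J\le\e^{N_1+1}$. We put $\delta'=\delta/(3J)$.
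\item $N$ is large; it is fixed in the proof of Lemma~\ref{lem:upper}.
\end{itemize}
Write $B_j(x)=B(x,10r_j)$ for $j\ge1$, and $B_0(x)=X$.

We use three invariant cutoffs, on fractions of degree at most $N$ and on $X$. The first, $P(v)$, is $0$ if $v$ has complexity at most $N$. It is $\infty$ if $\|f\|$, $\|f\|^{-1}$ or a coefficient of $\tau$ exceeds $\e^{-N-1}$. The second, $V_J(x,v)$, is $0$ if $|f(x)|\ge\e^{1/4}\|f\|$ and $\infty$ if $|f(x)|\le\e^{1/2}\|f\|$; it will only be evaluated together with $P(v)$. The third, $\vartheta_j(x,y)\in[0,1]$, is $1$ if $d(x,y)\le\e^{-\delta'}r_j$ and $0$ if $d(x,y)\ge\e^{-2\delta'}r_j$. For $j=J-1,\dots,0$, define
\begin{align*}
W_j(y,v)&:=P(v)+\inf_{v'}\big\{r_{j+1}^{2n-2}\|v-v'\|^2_{B_{j+1}(y)}+V_{j+1}(y,v')+P(v')\big\},\\
V_j(x,v)&:=\sup_\Gamma\sum_{y\in\Gamma}\min\{W_j(y,v),\vartheta_j(x,y)\},
\end{align*}
where $\Gamma$ runs over the $r_{j+1}$-separated subsets of $X$. By Lemma~\ref{lem:pack} these functions are invariant. As $\vartheta_0=1$, we write $V_0(v)$ for $V_0(x,v)$.

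The initial frame $(e_i)$ of $F$ consists of global sections of $F\otimes D(mk)$. Their norms are at most $e^{o(L)}$, and their determinant $q$ has norm $e^{o(L)}$. For a smooth section $u$ of $F$, the $q_i(u)$ are sections of a fixed line bundle on $X$. Let $\hat q_i(u)$ be their orthogonal projections to the holomorphic sections. Then $v(u):=q^{-1}\sum\hat q_i(u)e_i$ can be written as a fraction, and Hodge theory gives
\begin{equation}\label{root}
\|q_i(u)-\hat q_i(u)\|\le e^{o(L)}\|\dbar u\|,\qquad \int_X|q|^2|u-v(u)|^2\le e^{o(L)}\|\dbar u\|^2 .
\end{equation}

\begin{lemma}\label{lem:upper}
Suppose that $|u|\le C$ and $\|\dbar u\|^2\le\e^\ell$ for the metric $h$. Then $V_0(v(u))\le\e^{\ell-C_1\eta}$, with $C_1$ independent of $\eta$.
\end{lemma}
\begin{proof}
In this proof, constants in exponents are independent of $\eta$. Let $\mathfrak m$ be the measure $(|\dbar u|^2+\e^\ell)dV$.

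For $1\le j<J$ and $x\in X$, take the frame of Corollary~\ref{cor:uniform}(2) on $B(x,R)$, where $R=\e^{-2\delta}r_j$. The functions $q_i(u)$ are bounded and satisfy $|\dbar q_i(u)|\le C|\dbar u|$. On a coordinate ball of radius $cR$, they are within $CR\|\dbar u\|_{L^2(B(x,R))}$ of their Bergman projections in $L^2$. On $B(x,\e^{-\delta}r_j)$, Taylor polynomials of sufficiently high fixed order approximate these projections to within $\e^\ell r_j$. Substituting the polynomials in Cramer's rule gives a fraction $v_{j,x}$ with
\begin{equation}\label{approx}
\int_{B(x,\e^{-\delta}r_j)}|q|^2|u-v_{j,x}|^2\le\e^{-C\eta}r_j^2\,\mathfrak m(B(x,R)).
\end{equation}
For $j=J$, use the frame of Corollary~\ref{cor:uniform}(1), and approximate the functions $q_i(u)/q$ instead. We obtain \eqref{approx} with $v_{J,x}$ regular, so that $V_J(x,v_{J,x})=0$. For $j=0$, put $v_{0,x}=v(u)$ and use \eqref{root}. Fix $N$ so that all these fractions have complexity at most $N$.

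Suppose $d(x,y)\le\e^{-2\delta'}r_j$. By \eqref{remez} and the choice of $\delta$, each of the determinants attached to $(j,x)$ and $(j+1,y)$ is at least $\e^{C\eta}$ on nine tenths of $B_{j+1}(y)$. For $j=0$ we use here that the exponent in \eqref{remez} for the initial frame is independent of $\eta$. Combining \eqref{approx} with Corollary~\ref{cor:uniform}(3), we get
\begin{equation}\label{edge}
r_{j+1}^{2n-2}\|v_{j,x}-v_{j+1,y}\|^2_{B_{j+1}(y)}\le\e^{-C\eta}\,\mathfrak m\big(B(y,\e^{-2\eta}r_{j+1})\big).
\end{equation}

Take $v'=v_{j+1,y}$ throughout the recursion. Then $V_0(v(u))$ is bounded by a supremum, over trees, of the sum of the terms \eqref{edge} over the edges. In such a tree, the children of a node $x$ of level $j$ are $r_{j+1}$-separated and lie within $\e^{-2\delta'}r_j$ of $x$. By induction, a ball of radius $r_j$ contains at most $(C\e^{-4n\delta'})^j\le\e^{-C\eta}$ nodes of level $j$. So at each level the balls in \eqref{edge} have multiplicity at most $\e^{-C\eta}$. The sum is at most $J\e^{-C\eta}\mathfrak m(X)$.
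\end{proof}

\begin{lemma}\label{lem:lower}
For each $\theta>0$ there is a $c>0$ such that the following holds for $h'$. Suppose $P(v)<\infty$ and $V_j(x,v)<1$, and put $V=\e^{-\theta}(V_j(x,v)+\e^\ell r_j^{2n})$. Then there is a smooth section $u$ on $B_j(x)$, with uniformly moderate supremum, such that $\int|\dbar u|^2\le V$, and such that $r_j^{2n-2}|u-v|^2\le V$ outside a set of volume at most $\e^cr_j^{2n}$.
\end{lemma}
\begin{proof}
We begin with a Poincar\'e inequality. Let $w$ be a section on $B(y,4r)$ with moderate supremum, and suppose $|w|\le\kappa$ outside a set $S$ of volume at most $\e^cr^{2n}$. For a cutoff $\chi$, the inequalities of H\"older, Sobolev and Kato, together with \eqref{bochner}, give
\[
\|\chi w\|_{L^2(S)}\le C\e^{c/2n}r\big(\|\dbar(\chi w)\|+\|\chi w\|\big).
\]
Iterate this on a large fixed number of nested balls. For any fixed $A$, we obtain
\begin{equation}\label{poincare}
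\int_{B(y,2r)}|w|^2\le Cr^{2n}(\kappa^2+\e^A)+Cr^2\int_{B(y,4r)}|\dbar w|^2 .
\end{equation}

We argue by descending induction on $j$. For $j=J$, the denominator of $v$ is at least $\frac12\e^{1/2}\|f\|$ on $B_J(x)$, and we take $u=v$.

For $j<J$, put $r=r_{j+1}$ and let $\Gamma$ be a maximal $r$-separated subset of $B_j(x)$. Since $V_j(x,v)<1$, we have $\sum_\Gamma W_j(y,v)\le V_j(x,v)$. For each $y\in\Gamma$, choose a fraction $v_y$ which almost attains the infimum in $W_j(y,v)$. Let $u_y$ be the section provided for $v_y$ by induction, with $\theta/4$ in place of $\theta$. Put $w_y=\e^{-\theta/2}(W_j(y,v)+\e^\ell r^{2n})$. Then $\int|\dbar u_y|^2\le w_y$. Applying \eqref{remez} to the denominator of $v-v_y$, we also have $r^{2n-2}|u_y-v|^2\le w_y$ outside a subset of $B_{j+1}(y)$ of volume at most $\e^cr^{2n}$, for some $c>0$. If $y,y'\in\Gamma$ and $d(y,y')\le4r$, then \eqref{poincare} gives
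\[
r^{-2}\int_{B(y,2r)}|u_y-u_{y'}|^2\le C(w_y+w_{y'}).
\]

Set $u=\sum\chi_yu_y$, where $\chi_y$ is a partition of unity on $B_j(x)$ subordinate to the $B(y,2r)$, with $|d\chi_y|\le C/r$. Since $\sum\dbar\chi_y=0$, we get $\int|\dbar u|^2\le C\sum w_y\le V$. Outside the union of the exceptional sets, $\int|u-v|^2\le Cr^2\sum w_y$. As $r\le\e^\delta r_j$, Chebyshev's inequality gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $0<\ell<\ell_i(h)$, and choose $\eta$ with $(C_1+2)\eta<\ell$. Let $u_0,\dots,u_i$ be the first orthonormal eigensections for $h$. Represent the fractions $v(u_p)$ in the second realization by $v'_p$, using representatives $\hat q'_p$ of the tuples $\hat q_p=(\hat q_j(u_p))_j$. By Lemma~\ref{lem:upper}, the invariance of $V_0$ and $P$, and Lemma~\ref{lem:lower}, there are smooth sections $u'_p$ with
\[
\|\dbar u'_p\|^2_{h'}\le\e^{\ell-(C_1+1)\eta},
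\]
and with $|u'_p-v'_p|\le\e^{c}$ outside a set of volume $o(1)$.

We check that the $u_p'$ are independent. Let $u=\sum c_pu_p$ with $|(c_p)|=1$. By \eqref{sup} and \eqref{remez}, $\|qu\|\ge e^{-o(L)}$. So \eqref{root} gives $\|\sum c_p\hat q_p\|=e^{o(L)}$, uniformly in $(c_p)$. This says that the $\hat q_p$ are orthonormal over $\K$, so the same estimate holds for the $\hat q'_p$. By Hadamard's inequality and \eqref{remez}, $|\sum c_pv'_p|_{h'}\ge e^{-o(L)}$ on half of $X$. Hence $\|\sum c_pu'_p\|_{h'}\ge e^{-o(L)}$.

The min-max principle now gives $\ell_i(h')\ge\ell-(C_1+1)\eta$. Let $\eta\to0$ and $\ell\to\ell_i(h)$, and then exchange $h$ and $h'$.
\end{proof}

\section{Proofs of Theorems A and B}\label{sec:final}

For $b\in T$, consider the matrix which expresses an $L^2(h_b)$-orthonormal basis of $H^0(E_b(k))$ in our algebraic basis. Let $G(b)$ be the logarithm of the larger of the operator norms of this matrix and its inverse. Hermite--Einstein metrics on stable bundles depend continuously on the holomorphic structure, by the implicit function theorem. So $G$ is continuous, as are the functions in Theorems~A and~B.

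\subsection{Uniqueness of the limit}

\begin{proposition}\label{prop:unique}
Consider two matched realizations, in each of which $G(b)=O(L)$. Let $h,h'$ be their Hermite--Einstein metrics, with orthonormal bases $\xi,\xi'$. Then each of $h,h'$ is controlled by both $\xi$ and $\xi'$.
\end{proposition}
\begin{proof}
Both $\xi$ and $\xi'$ are bases over $\K$, and by Proposition~\ref{prop:basis} they control $h$ and $h'$, respectively. For a basis over $\K$, put $\cM^{\NA}=\alpha_1\log|R_1|-\alpha_2\log|R_2|$. By \eqref{chow}, in either realization
\[
\cM(\FS(\xi'))-\cM(\FS(\xi))=\big(\cM^{\NA}(\xi')-\cM^{\NA}(\xi)\big)L+o(L).
\]
By Proposition~\ref{prop:basis}, the left side is at least $-C$ in the first realization and at most $C$ in the second. So $\cM^{\NA}(\xi')=\cM^{\NA}(\xi)$, and $\cM(\FS(\xi'))=o(L)$ in the first realization.

In that realization, let $g$ be the result of running the heat flow from $\FS(\xi')$ for unit time. By \eqref{fs}, the initial metric has $\|K\|_{L^1}\le C$ and $|\xi'_i|\le e^{o(L)}$. Thus $g$ is controlled by $\xi'$, and $\cM(g)=o(L)$. Theorems~\ref{thm:transfer} and~\ref{thm:select} give
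\[
\mathsf n_{h'}=\mathsf n_g\preceq\mathsf n_h .
\]
By symmetry $\mathsf n_h\preceq\mathsf n_{h'}$, so equality holds. Theorem~\ref{thm:select} now gives $d_\infty(g,h)=o(L)$, so $h$ is controlled by $\xi'$. The other assertion is symmetric.
\end{proof}

The hypothesis on $G$ is automatic.

\begin{proposition}\label{prop:growth}
We have $G(b)\le C\log(2+|b|)$ on $T$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence $b$ such that $L:=G(b)\to\infty$ and $\log(2+|b|)=o(L)$. It defines a realization, and a seminorm $e^{-v}$ on $\C[T]$ with $v\ge0$. We construct a second realization with the same seminorm on $k_0[T]$, and with $G(b')=o(L')$.

Take finitely many $P_i\in k_0[T]$, and let $Y\subset T$ be the subvariety defined by the ideal $\{v=\infty\}$. Choose a resolution of $Y$ on which the nonzero $P_i|_Y$ have simple normal crossings. As $v\ge0$, the valuation $v$ has a center there. Near a general point of this center, each nonzero $P_i|_Y$ is a unit times a monomial in local coordinates $z_j$ which vanish on the center. Take a holomorphic arc $b(t)$ through this point whose orders of vanishing along the $z_j$ are integers $m_j$, with $m_j/M$ close to $v(z_j)$ for some large $M$. Put $L'=M\log(1/|t|)$. For small $t$, the numbers $|P_i(b(t))|^{1/L'}$ are close to $e^{-v(P_i)}$. Also $G(b(t))/L'$ is close to $0$, because $b(0)\in T$. A diagonal argument gives the second realization.

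Match the two realizations by Lemma~\ref{lem:iso}. By Proposition~\ref{prop:unique}, each of $\xi,\xi'$ has coefficients of absolute value at most $1$ in terms of the other. Since $G(b')=o(L')$, the same holds for $\xi'$ and the algebraic basis. Therefore $G(b)=o(L)$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~A}
We use the following criterion. Let $Y$ be affine over $k_0$, and let $f\ge0$ be continuous on $Y(\C)$. Suppose that, for all scales and moderate sequences $y$, the limit of $f(y)^{1/L}$ is finite and depends only on the seminorm induced on $k_0[Y]$. Then $f$ is hybrid continuous, and $f^{\NA}$ depends only on the restriction of a seminorm to $k_0[Y]$.

Indeed, consider a net $(y,\rho)$ which converges to a point of $Y^{\mathrm{an}}$, and along which $f(y)^\rho$ has a limit in $[0,\infty]$. Since $k_0[Y]$ is countable, we can extract a sequence with the same limits for $f$ and for all elements of $k_0[Y]$. So $f^\rho$ has a finite limit at each point of $Y^{\mathrm{an}}$, and it extends continuously by density.

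Apply this to affine open subsets of the total space of $\cE$. Take two sequences $(b,x,e)$ and $(b',x',e')$ which induce the same seminorm over $k_0$, and allow different K\"ahler forms for the two. By Lemma~\ref{lem:iso}, we can match the realizations so that the sequences define the same $\K$-point. By Propositions~\ref{prop:growth} and~\ref{prop:unique}, the two Hermite--Einstein metrics are controlled by the same basis. Lemma~\ref{lem:flat} provides a flat $a$ and a corresponding frame for the first metric. By Theorem~\ref{thm:local}, the same frame works for the second. Formula \eqref{point} shows that $|e|_h^{1/L}$ and $|e'|_{h'}^{1/L'}$ have the same finite limit. This limit is nonzero unless $e=0$ over $\K$.

This proves hybrid continuity, independence of $\omega$, and Galois invariance. Homogeneity and the ultrametric inequality follow by density from $|ce|^\rho=|c|^\rho|e|^\rho$ and $|e_1+e_2|^\rho\le2^\rho\max\{|e_1|^\rho,|e_2|^\rho\}$. \qed

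\subsection{Proof of Theorem~B}
We use the same criterion on $T$. For matched realizations, the Hermite--Einstein metrics are controlled by the same basis. By Theorem~\ref{thm:transfer} they have the same exponents $\ell_i$, which are finite for $i\ge1$ by Lemma~\ref{lem:gap}.

For the curvature, note that $\max\{1,\sup|\Theta_b|\}=\max_x\varrho(x)^{-2}$. By Lemma~\ref{lem:flat}, the limit of $L^{-1}\log(1+\sup|\Theta_b|)$ is twice the maximum, over $x\in X(\K)$, of the infimum of the flat $a$ at $x$. It is finite, because the maximum is attained. By Theorem~\ref{thm:local} it is the same in both realizations. \qed

\subsection{Proof of Corollary~C}
Put $\rho=1/\log(1/|t|)$. As $t\to0$, the point $(e(t),\rho)$ converges in the hybrid space to the seminorm $P\mapsto\exp(-\mathrm{ord}_0P(e(t)))$, which does not lie on the zero section. Apply Theorem~A at this point, and Theorem~B at its image in $T^{\mathrm{an}}$. \qed

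\end{document}
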